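\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{Non-integrable weight systems in hyperbolic\\ $3$-manifolds and in the thickened torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Kontsevich's theorem every rational weight system comes from a Vassiliev invariant of links in $\R^3$. We show that the corresponding statement for a $3$-manifold can be false even if the obstructions from string topology vanish. It fails in degree $3$ in every closed hyperbolic Dehn filling of a once-punctured torus bundle, and so in infinitely many hyperbolic homology spheres. It fails in degree $11$ in every oriented $3$-manifold containing an incompressible torus, boundary parallel or not. In particular there is no universal Vassiliev invariant for links in the thickened torus, or in the complement of any non-trivial knot.

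\medskip\noindent\textbf{AMS Classification}\quad 57K16; 57K31, 57K32, 55P50

\noindent\textbf{Keywords}\quad $3$-manifold, Vassiliev invariant, weight system, Kontsevich integral, string topology, Yang-Baxter equation
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

In 1993 Kontsevich proved the fundamental theorem of Vassiliev theory: a $\Q$-valued function on chord diagrams which satisfies the one-term and four-term relations is the top derivative of a link invariant \cite{Ko}, \cite{B1}. The statement makes sense in any oriented $3$-manifold $M$, once chord diagrams are equipped with homotopy classes of maps into $M$. Where it holds, it reduces the rational Vassiliev theory of $M$ to combinatorics of the fundamental group.

Andersen, Mattes and Reshetikhin proved it for cylinders over compact surfaces with boundary, and used it to quantize the Poisson algebra of chord diagrams on the surface \cite{AMR}. Further manifolds were treated by Lieberum \cite{Li}. Cylinders over closed surfaces of positive genus were left open, and the construction of a universal invariant for them is a problem of Kohno in \cite{O}. For braids on these surfaces a universal invariant does exist \cite{GP}, although it cannot be multiplicative \cite{BF}.

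The known obstructions in a general $3$-manifold come from singular tori and spheres \cite{V}, \cite{KiL}. Lin and Kalfagianni showed that in their absence local conditions suffice to integrate an invariant of singular links by one step \cite{L}, \cite{Kal}, \cite{KL}. In the setting of link homotopy, Kaiser \cite{K} identified these obstructions with a deformation of the string bracket of Chas and Sullivan \cite{CS}. He proved that the homotopy skein module is free exactly if the deformed bracket vanishes, as it does for hyperbolic manifolds and for the thickened torus. This suggests that string topology might be all that stands between the homotopy theory of loops and the quantum theory of links. So one is led to ask: \textit{Does Kontsevich's theorem hold in every irreducible $3$-manifold in which all essential singular tori are homotopic into the boundary?}

We show that the answer is no, both for closed hyperbolic manifolds and for the thickened torus. As far as we know these are the first counterexamples under this hypothesis.

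The idea is as follows. The string bracket moves a loop along a closed path in the free loop space and records its crossings with a link. In Vassiliev theory one can also move a \textit{linear combination of singular links}, along a path which closes up only \textit{modulo the four-term relation}. Such a path need not come from an essential torus. We give two constructions. In the first, a combination of two chord diagrams on the punctured torus turns out to be invariant under the whole mapping class group, so it can be carried around any punctured torus bundle. In the second, one of three curves on the torus is translated through a full period. The path closes up because Yang's solution of the Yang-Baxter equation is valid for chord diagrams up to degree three. In both cases the main work is to find a weight system which detects the resulting relation.

Section 1 contains the definitions and the results. The weight system for the hyperbolic case is constructed in section 2, and shown not to be integrable in section 3. Sections 4 and 5 do the same for the torus. They are independent of sections 2 and 3.

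\section{Statement of the main results}

Throughout, $M$ is a connected oriented $3$-manifold and coefficients are rational. Links are oriented and unframed, and their components are numbered (see remark 1). Paths are composed from left to right.

A link invariant $v$ is extended to singular links, i.e.\ immersions with finitely many transverse double points, by $v(L_\times)=v(L_+)-v(L_-)$. It has \textit{order} $\le n$ if it vanishes on singular links with $n+1$ double points.

A \textit{chord diagram in $M$} of degree $n$ is a graph, consisting of numbered oriented circles and $n$ chords with distinct ends on the circles, together with a free homotopy class of maps from this graph into $M$. A singular link determines such a diagram, with one constant chord for each double point. Every diagram arises in this way.

\begin{definition}
A \textit{weight system} of degree $n$ in $M$ is a $\Q$-valued function $w$ on the chord diagrams of degree $n$ in $M$ with the following two properties.

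\smallskip
\noindent (1T)\quad $w$ vanishes if some chord has adjacent ends and forms a null-homotopic loop with the arc between them.

\smallskip
\noindent (4T)\quad Suppose that three short arcs $1,2,3$ of a diagram of degree $n-2$ are mapped into a ball. Let $t_{ij}$ denote a chord in this ball joining the arcs $i$ and $j$. Then $w$ takes the same value on the three commutators
$$[t_{13},t_{12}],\qquad [t_{12},t_{23}],\qquad [t_{23},t_{13}].$$
Here the order of the factors in a product is their order along the common arc.
\end{definition}

If $v$ has order $\le n$, then its value on a singular link with $n$ double points depends only on the chord diagram, and the resulting function is a weight system, the \textit{symbol} of $v$ (see \cite{V}, \cite{AMR}, \cite{Li}). A weight system is \textit{integrable} if it is a symbol. We say that \textit{Kontsevich's theorem holds in $M$} if all weight systems in $M$ are integrable.

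\begin{theorem}
Let $M$ be a closed oriented hyperbolic $3$-manifold which is a Dehn filling of a once-punctured torus bundle over the circle. Then there is a weight system of degree $3$ for $2$-component links in $M$ which is not integrable.
\end{theorem}

\begin{example}
The exterior of the figure-eight knot is a once-punctured torus bundle, and $1/n$-surgery on this knot is hyperbolic for $|n|\ge 2$ \cite{T}. So Kontsevich's theorem fails in infinitely many hyperbolic integral homology spheres.
\end{example}

\begin{theorem}
Suppose that $M$ contains an embedded $\pi_1$-injective torus, possibly boundary parallel. Then there is a weight system of degree $11$ for $7$-component links in $M$ which is not integrable.
\end{theorem}

Theorem 2 applies to $T^2\times[0,1]$ and to every oriented non-compact hyperbolic $3$-manifold of finite volume.

Let $\mathcal{A}_n(M)$ be the vector space of chord diagrams of degree $n$ in $M$ modulo the relations (1T) and (4T). A \textit{universal Vassiliev invariant} is a link invariant with values in $\prod_n\mathcal{A}_n(M)$ which maps each singular link to its chord diagram plus terms of higher degree. If it exists then Kontsevich's theorem holds in $M$. So Kohno's problem has no solution in genus one:

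\begin{corollary}
There is no universal Vassiliev invariant for links in $T^2\times[0,1]$.
\end{corollary}

The exterior of a non-trivial knot has incompressible boundary. The exterior of the unknot is the cylinder over an annulus, to which \cite{AMR} and \cite{Li} apply. Hence:

\begin{corollary}
Kontsevich's theorem holds in the exterior of a knot in $S^3$ if and only if the knot is trivial.
\end{corollary}

Theorem 1 will follow from a criterion which does not mention geometry. Recall that a subgroup $H$ of a group is \textit{malnormal} if $H\cap xHx^{-1}=1$ for all $x\notin H$.

\begin{theorem}
Suppose that the interior of $M$ contains a bundle over the circle whose fibre $F$ is a torus with one open disk removed. Let $\kappa\in\pi_1(M)$ be an element in the image of $\pi_1(F)$ such that

\smallskip
\noindent {\rm (i)}\quad $\langle\kappa\rangle$ is infinite and malnormal, and

\noindent {\rm (ii)}\quad the class of $\partial F$ is not in the normal closure of $\kappa$.

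\smallskip
\noindent Then there is a weight system of degree $3$ for $2$-component links in $M$ which is not integrable.
\end{theorem}

\begin{remark}
(a)\quad The numbering of components is not essential. In theorems 1 and 3 the two components are distinguished by their homotopy classes. In general let $w$ be a non-integrable weight system for $r$ numbered components. Call a null-homotopic circle with a single chord end a \textit{tag}. For a diagram $D$ without numbering, consider all ways to number $r$ of its circles so that the others are tags attached to numbered circles, with exactly $i+1$ tags on the $i$-th circle. Let $w'(D)$ be the sum of the values of $w$ on the diagrams obtained by erasing the tags. This is a weight system, because for each numbering a commutator involving an unnumbered circle contributes zero. Suppose that $w'$ is the symbol of $v'$. Attach $i+1$ small circles by double points to the $i$-th component of a numbered link and evaluate $v'$. This defines an invariant with symbol $w$, a contradiction.

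\noindent (b)\quad Corollary 1 also holds for framed links, see remark 4.
\end{remark}

Our constructions do not decide the following.

\begin{question}
(a)\quad Does Kontsevich's theorem fail in \textit{every} closed hyperbolic $3$-manifold, and in the cylinder over every closed surface of genus at least two?

\noindent (b)\quad Are there counterexamples for knots in the manifolds of theorem 1, or in $T^2\times[0,1]$?
\end{question}

\section{A weight system associated to a malnormal subgroup}

Let $\pi=\pi_1(M,*)$ and let $\langle\kappa\rangle$ be an infinite malnormal subgroup. Let $\pi'$ be the normal closure of $\kappa$. By malnormality $\langle\kappa\rangle$ acts freely on $\pi\setminus\pi'$ by conjugation. So we can choose a function
\begin{equation}\label{phi}
\varphi:\pi\setminus\pi'\to\Z\qquad\text{with}\qquad \varphi(\kappa g\kappa^{-1})=\varphi(g)+1 .
\end{equation}
Our weight system is supported on diagrams with a null-homotopic circle $O$ and a circle $K$ homotopic to $\kappa$. If there is only one chord end on $K$, it will be given by a formula in $\varphi$. To extend it to all diagrams we use Jacobi diagrams, with the relations AS, IHX and STU of \cite{B1}.

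Consider vertex-oriented uni-trivalent graphs with six vertices. Each univalent vertex either lies on an oriented circle $O$ or is one of $p$ numbered \textit{free ends}. A \textit{diagram} $D$ is such a graph, including $O$, with a map into $M$ which sends the free ends to $*$ and is null-homotopic on $O$. It is considered up to homotopy relative to the free ends.

Let $\widehat D$ be the graph obtained by collapsing $O$ to a vertex and identifying all free ends with a base point. The map into $M$ induces a homomorphism $\pi_1(\widehat D)\to\pi$. If $\widehat D$ is connected, then counting vertices and edges shows that $\pi_1(\widehat D)$ is free of rank two. Call $D$ \textit{good} if $\widehat D$ is connected and the image of $\pi_1(\widehat D)$ in $\pi/\pi'$ is not abelian. We will use the following consequence several times.

\smallskip
\noindent $(*)$\quad \textit{If $D$ is good, then neither a member of a basis of $\pi_1(\widehat D)$ nor the commutator of a basis is mapped into $\pi'$.}

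\smallskip
Let $V_p$ be the span of the good diagrams with $p$ free ends, modulo AS, IHX, STU, and modulo the diagrams with exactly one vertex on $O$. The three local relations take place in balls of $M$ and preserve goodness. Note that $V_0=0$. The symmetric group $\Sigma_p$ acts on $V_p$. There are also commuting automorphisms $\kappa_1,\dots,\kappa_p$, where $\kappa_i$ puts the loop $\kappa$ in front of the edge starting at the $i$-th free end.

We first define a functional on $V_1$. Let $D$ be a good diagram with one free end. A \textit{state} $\sigma$ is a choice of cyclic order at each trivalent vertex off $O$. Let $|\sigma|$ be the number of vertices where it differs from the given order. Together with the cyclic order along $O$, a state makes $\widehat D$ into a ribbon graph. The corresponding surface is a pair of pants or a one-holed torus. Let $\lambda_\sigma\in\pi$ be the class of its boundary loop through the free end. By $(*)$ we have $\lambda_\sigma\notin\pi'$.

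If $D$ has no trivalent vertex off $O$, then it consists of an edge from $*$ to $O$ and two chords of $O$. The chords determine elements $g^{\pm1},h^{\pm1}\in\pi\setminus\pi'$, and we put
$$\psi(D)=\varphi(g)+\varphi(g^{-1})+\varphi(h)+\varphi(h^{-1}).$$
Otherwise put $\psi(D)=0$. Define
\begin{equation}\label{wone}
w_1(D)=4\sum_\sigma(-1)^{|\sigma|}\varphi(\lambda_\sigma)-\psi(D).
\end{equation}

\begin{lemma}
Formula \eqref{wone} defines a functional on $V_1/(1-\kappa_1)V_1$.
\end{lemma}

\begin{proof}
The state sum is the usual $\mathfrak{gl}_N$ expansion into ribbon graphs \cite{B1}. It satisfies AS by construction. It satisfies IHX and STU because contracting an edge of a ribbon graph does not change the boundary loops. The function $\psi$ satisfies these relations because it vanishes in the presence of a trivalent vertex and does not depend on the order of the vertices along $O$. If there is just one vertex on $O$, then its neighbour is trivalent and the two cyclic orders there cancel.

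The operation $\kappa_1$ conjugates all loops by $\kappa$. By \eqref{phi} it changes $w_1(D)$ by $4-4=0$ if there is no trivalent vertex off $O$, and by $4\sum_\sigma(-1)^{|\sigma|}=0$ otherwise.
\end{proof}

\begin{lemma}
For $p\ge2$ the module $V_p$ is free over $\Q[\kappa_1^{\pm1},\dots,\kappa_p^{\pm1}]$.
\end{lemma}

\begin{proof}
For a diagram $D$ let $S_{ij}\subset\pi$ be the set of classes of paths in $D$ from the $i$-th to the $j$-th free end. The relations preserve the family $(S_{ij})$, so $V_p$ is graded by these families. The element $\kappa_1^{m_1}\cdots\kappa_p^{m_p}$ permutes the graded pieces according to $S_{ij}\mapsto\kappa^{m_i}S_{ij}\kappa^{-m_j}$. It suffices to show that if it fixes the family of a good diagram with at least two vertices on $O$, then all $m_i$ vanish.

Collapse $O$ but keep the free ends apart. Let $b(C)$ be the first Betti number of a component $C$ of this graph, and let $e(C)\ge1$ be its number of free ends. Then
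$$\sum_C\bigl(b(C)+e(C)-1\bigr)=2 .$$
All univalent vertices are now free ends, so $e(C)\ge2$ if $C$ is a tree. Thus each summand is positive. If $b(C)=2$ for some $C$ then $p=1$. So $b(C)\le 1$ for all $C$.

Let $C$ contain the $i$-th free end and suppose $m_i\ne0$. If $b(C)=1$ then $S_{ii}=\langle x\rangle$, where $x\notin\pi'$ by $(*)$. Since $\kappa^{m_i}$ normalizes this cyclic group, a non-zero power of $\kappa$ commutes with $x$. If $b(C)=0$, choose a second free end $j$ of $C$. Then $S_{ij}=\{x\}$, again with $x\notin\pi'$, and $\kappa^{m_i}=x\kappa^{m_j}x^{-1}$. In both cases malnormality gives $x\in\langle\kappa\rangle\subset\pi'$, a contradiction.
\end{proof}

Now place the free ends, in their order, on an oriented interval which is mapped to $*$, and impose the STU relation along this interval as well. Let $U$ be the resulting quotient of $\bigoplus_pV_p$, and let $U_p$ be the image of $V_1\oplus\dots\oplus V_p$. The Poincar\'e-Birkhoff-Witt theorem for diagrams states that the natural map from the coinvariants is an isomorphism
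\begin{equation}\label{pbw}
(V_p)_{\Sigma_p}\cong U_p/U_{p-1}.
\end{equation}
This is \cite[theorem 8]{B1}. Its proof only changes diagrams near the interval, so it is not affected by the circle $O$ or by the map into $M$. In particular $U_1=V_1$.

We write an element $y\in V_p$ symbolically as the word $\xi_1\xi_2\cdots\xi_p$ of its free ends. Reordering the letters means reordering the ends, and a bar over $\xi_i$ means that $\kappa_i$ has been applied. The STU relation reads $\xi\eta-\eta\xi=[\xi,\eta]$, where the bracket joins two ends at a new trivalent vertex. Sliding this vertex along $\kappa$ gives $[\bar\xi,\bar\eta]=\overline{[\xi,\eta]}$. Define $\rho:V_p\to U$ by
$$\rho(\xi_1\xi_2\cdots\xi_p)=\xi_1\xi_2\cdots\xi_p-\xi_2\cdots\xi_p\bar\xi_1 .$$
Let $R_p=\rho(V_1)+\dots+\rho(V_p)\subset U_p$ and $R=\bigcup_pR_p$.

\begin{lemma}
$U_1\cap R=(1-\kappa_1)V_1$.
\end{lemma}

\begin{proof}
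Since $R_1=(1-\kappa_1)V_1$, it suffices to show for $p\ge2$ and $y\in V_p$ that $\rho(y)\in U_{p-1}$ implies $\rho(y)\in R_{p-1}$.

By STU, permuting the ends $2,\dots,p$ does not change $\rho(y)$ modulo $R_{p-1}$. So we can assume that $y$ is symmetric in these ends. Let $y_i$ be the result of exchanging the ends $1$ and $i$ in $y$. By \eqref{pbw} the symmetrization of $(1-\kappa_1)y$ vanishes, that is
$$\sum_i(1-\kappa_i)y_i=0\quad\text{in }V_p .$$
By lemma 2 the elements $1-\kappa_i$ form a regular sequence on $V_p$. Exactness of the Koszul complex gives $y_i=\sum_j(1-\kappa_j)y_{ij}$ with $y_{ij}=-y_{ji}$. After averaging over $\Sigma_p$ we can assume $\sigma y_{ij}=y_{\sigma(i)\sigma(j)}$ for all $\sigma\in\Sigma_p$. Then $y_{12}$ is antisymmetric in its first two ends, and
$$\rho(y)\equiv(p-1)\,\rho\bigl((1-\kappa_2)y_{12}\bigr)\pmod{R_{p-1}} .$$
Write $y_{12}=\xi\eta u$, where $u$ stands for the remaining ends. Modulo $R_{p-1}$,
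$$\rho\bigl((1-\kappa_2)y_{12}\bigr)\equiv\rho(\xi\eta u)-\rho(\xi u\bar\eta)
=\xi\eta u-\eta u\bar\xi-\xi u\bar\eta+u\bar\eta\bar\xi .$$
By antisymmetry the two middle terms cancel, and the two outer terms add up to
$$\tfrac12\bigl([\xi,\eta]u-u[\bar\xi,\bar\eta]\bigr)=\tfrac12\rho([\xi,\eta]u)\in R_{p-1}.$$
This proves the lemma.
\end{proof}

By lemmas 1 and 3 we can extend $w_1$ to a functional on $U/R$. Fix an extension. Let $D$ be a connected chord diagram of degree $3$ in $M$ on two circles $O,K$, such that $O$ is null-homotopic, $K$ is freely homotopic to $\kappa$, and the image of $\pi_1(D)$ in $\pi/\pi'$ is not abelian. Choose a short arc of $K$ without chord ends. Deform the map so that this arc traverses $\kappa$ and the rest of $K$ is mapped to $*$. Deleting the arc gives an element of $U$. Let $w(D)$ be the value of the functional on this element. On all other chord diagrams put $w=0$.

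\begin{lemma}
The function $w$ is a well-defined weight system of degree $3$ in $M$.
\end{lemma}

\begin{proof}
Moving the short arc past a chord end changes the element of $U$ by an element of $R$. For a fixed arc the element is unique up to dragging the whole interval along an element of the centralizer of $\kappa$. This centralizer is $\langle\kappa\rangle$, and dragging along $\kappa$ has the same effect as moving the arc once around $K$. So $w$ is well-defined.

The diagrams in a four-term relation all become the same when the three arcs and two chords are collapsed. So either all or none of them satisfy our conditions. In the first case choose the short arc away from the three arcs. Then the relation follows from STU. Finally, a chord as in (1T) gives a member of a basis of $\pi_1(\widehat D)$ which maps trivially. So such a diagram does not satisfy our conditions.
\end{proof}

\section{Proof of theorems 1 and 3}

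Let $F$ be the one-holed torus and let $a,b$ be a basis of $\pi_1(F)$. Consider a circle which is mapped to the base point, with four points $1,2,3,4$ in cyclic order. For $g,h\in\pi_1(F)$ let $\mathsf X(g,h)$ be the chord diagram in $F\times[0,1]$ with a chord from $1$ to $3$ representing $g$ and a chord from $2$ to $4$ representing $h$. Let $\mathsf P(g,h)$ be the diagram with chords from $1$ to $2$ and from $3$ to $4$ representing $g$ and $h$. Both are unchanged if $g$ and $h$ are conjugated simultaneously. Put
$$\mathsf E(g,h)=\mathsf X(g,h)-\mathsf X(g,h^{-1})\in\mathcal A_2(F\times[0,1]).$$

\begin{lemma}
The element $\mathsf E(a,b)$ is invariant under all orientation preserving homeomorphisms of $F$.
\end{lemma}

\begin{proof}
Rotating the circle gives $\mathsf X(g,h)=\mathsf X(h,g^{-1})$, and hence $\mathsf E(g,h)=\mathsf E(h,g^{-1})$.

Next take three arcs $1,2,3$ in cyclic order such that the chords from $1$ to $2$, from $1$ to $3$ and from $2$ to $3$ represent $g$, $h$ and $g^{-1}h$. The relation $[t_{13},t_{12}]=[t_{12},t_{23}]$ becomes
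$$\mathsf X(g,h)-\mathsf X(g,g^{-1}h)=\mathsf P(g,h^{-1})-\mathsf P(g,g^{-1}h).$$
Replace $h$ by $h^{-1}g$, and note that the pair $(g,g^{-1}h^{-1}g)$ is conjugate to $(g,h^{-1})$. This gives
$$\mathsf X(g,h^{-1}g)-\mathsf X(g,h^{-1})=\mathsf P(g,g^{-1}h)-\mathsf P(g,h^{-1}).$$
The sum of the two equations is $\mathsf E(g,h)=\mathsf E(g,g^{-1}h)$.

By Nielsen's theorem the outer automorphism group of $\pi_1(F)$ is $GL_2(\Z)$. The two substitutions generate the subgroup $SL_2(\Z)$.
\end{proof}

\begin{proof}[Proof of theorem 3]
Write the bundle as $F\times[0,1]/(x,1)\sim(\alpha(x),0)$. The monodromy $\alpha$ preserves orientation because $M$ is oriented. We can take the base point $*$ on $\partial F$. Choose a knot $K\subset F\times(\frac13,\frac23)$ representing $\kappa$, whose projection to $F$ is a loop $k$ meeting $\partial F$ only in $*$. Suppose that the weight system $w$ of lemma 4 is the symbol of an invariant $v$.

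For a knot $J$ in the interior of $F\times[0,1]$ let $J^-$ and $J^+$ be its copies in $F\times(0,\frac13)$ and $F\times(\frac23,1)$. Put $v_\pm(J)=v(J^\pm\cup K)$. Pushing $J^+$ upwards through the gluing shows $v_+(J)=v_-(\alpha J)$. The invariant $v_-$ has order $\le2$, because $w$ vanishes on diagrams without a chord end on $K$. Choose singular knots $J_1,J_2$ with the chord diagrams $\mathsf X(a,b)$ and $\mathsf X(a,b^{-1})$. Applying the symbol of $v_-$ to lemma 5 we get
\begin{equation}\label{around}
v_+(J_1)-v_+(J_2)=v_-(J_1)-v_-(J_2).
\end{equation}

On the other hand we can push $J_i^+$ downwards through $K$. Assume that the projection $j$ of $J_i$ is in general position with respect to $k$. Then, up to a sign independent of $i$,
$$v_+(J_i)-v_-(J_i)=\sum_{q\in j\cap k}\varepsilon_q\,w(D_q).$$
Here $\varepsilon_q$ is the intersection sign and $D_q$ has a third chord at $q$. By assumption (ii) the image of $\pi_1(D_q)$ in $\pi/\pi'$ is not abelian. Since $D_q$ has a single chord end on $K$, formula \eqref{wone} applies:
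$$w(D_q)=4\varphi(\lambda_q)-\psi(D_q).$$
To describe $\lambda_q$, smooth $j$ at the two double points of $J_i$. The result is a single closed curve $\ell$. The element $\lambda_q$ is the class of $\ell$, based at $q$ and joined to $*$ by the initial arc of $k$.

Lift $k$ to an arc $\tilde k$ in the universal cover of $F$. Its ends lie in the boundary. The curve $j$ is null-homotopic, so its lifts are closed curves, and each of them has intersection number zero with $\tilde k$. The number $\psi(D_q)$ depends only on the lift of $j$ which meets $\tilde k$ above $q$. Thus $\sum_q\varepsilon_q\psi(D_q)=0$.

The sum $\sum_q\varepsilon_q\varphi(\lambda_q)$ is unchanged by a homotopy of $\ell$ in the interior of $F$, since intersection points are created in pairs with equal $\lambda_q$ and opposite signs. Reading off the smoothing shows that $\ell$ represents $ab^{-1}a^{-1}b$ for $i=1$ and $aba^{-1}b^{-1}$ for $i=2$. So $\ell$ is homotopic to a curve parallel to $\partial F$, with opposite orientations in the two cases. This curve meets $k$ twice, with opposite signs: just after the start of $k$ and just before its end. The two elements $\lambda_q$ are of the form $c$ and $\kappa c\kappa^{-1}$. By \eqref{phi} the sum is $\pm1$, and the sign is opposite for $i=1$ and $i=2$.

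So the two sides of \eqref{around} differ by $\pm8$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem 1]
The image $H$ of $\pi_1(F)$ in $\pi=\pi_1(M)$ is normal with cyclic quotient. The quotient is finite, because otherwise the filling slope is $\partial F$ and $M$ is a torus bundle. Since $\pi$ is not solvable, $H$ is not abelian. So the class of $\partial F$ is non-trivial in $\pi$. By residual finiteness there is a normal subgroup $N\subset H$ of finite index in $\pi$ which does not contain this class.

In a closed hyperbolic $3$-manifold the number of oriented primitive closed geodesics of length $\le L$ is asymptotic to $e^{2L}/2L$ \cite{Ma}. Hence $\pi$ has only $O(Le^{L})$ conjugacy classes of proper powers of length $\le L$. Each of them contains at most $[\pi:N]$ conjugacy classes of $N$. The same asymptotic formula, applied to the cover with group $N$, now gives a non-trivial $\kappa\in N$ which is not a proper power in $\pi$. Maximal cyclic subgroups of $\pi$ are malnormal, and the normal closure of $\kappa$ lies in $N$. So theorem 3 applies.
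\end{proof}

\begin{remark}
The only torus swept out by the smoothed curve $\ell$ is the boundary of the bundle, which is compressible in $M$. Accordingly the two terms $c$ and $\kappa c\kappa^{-1}$ cancel in the string bracket, where only conjugacy classes are remembered. They can be separated by $w$ because the failure of $\varphi$ to be a class function cancels between the two parts of \eqref{wone}.
\end{remark}

\section{A weight system on the torus}

Let $T^2=\R^2/\Z^2$ and put $e_1=(1,0)$, $e_2=(1,1)$, $e_3=(0,1)$. Any two of these vectors form a basis of $\Z^2$, and $e_1-e_2+e_3=0$. Let $G=\Z^2/2\Z^2$.

Our weight system imitates a sum of triple linking numbers whose coefficients are polynomials in linking numbers. Invariants of this shape were used for links in $S^3$ by Mellor and Thurston \cite{MT}. The coefficients come from the following syzygy.

Take variables $x_a,y_a,z_a$ for $a\in G$. A \textit{triangle} is one of the sixteen triples $\Delta=(a,b,c)\in G^3$ with $a+b+c=0$. Put
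$$Q_\Delta=x_ay_b-x_az_c+y_bz_c .$$

\begin{lemma}
There are homogeneous cubic polynomials $f_\Delta$ with $\sum_\Delta f_\Delta Q_\Delta=0$, such that $\sum_\Delta f_\Delta$ becomes $-16x_0y_0z_0$ when all variables with non-zero index are set equal to zero.
\end{lemma}

\begin{proof}
For each character $\chi$ of $G$ put
$$X_\chi=\sum_a\chi(a)x_a,\qquad Y_\chi=-\sum_a\chi(a)y_a,\qquad Z_\chi=\sum_a\chi(a)z_a .$$
Then
$$E(\chi,\chi'):=-\sum_{\Delta=(a,b,c)}\chi(a)\chi'(b)Q_\Delta
=X_\chi Y_{\chi'}+Y_{\chi\chi'}Z_\chi+Z_{\chi'}X_{\chi\chi'} .$$
Denote the trivial character by $0$ and the others by $1,2,3$. Let $m=X_1Y_2Z_3$. We claim that $mE(0,0)$ lies in the ideal generated by the other fifteen polynomials $E(\chi,\chi')$. All congruences below are modulo this ideal.

Put $P_X=Y_0+Z_0$, $P_Y=Z_0+X_0$ and $P_Z=X_0+Y_0$. For $i\ne0$ the polynomials $E(i,0)$, $E(0,i)$, $E(i,i)$ give
$$Y_iZ_i\equiv-P_XX_i,\qquad Z_iX_i\equiv-P_YY_i,\qquad X_iY_i\equiv-P_ZZ_i .$$
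Hence $Y_2^2-P_ZP_X$ annihilates $X_2$ and $Z_2$. It also annihilates $Z_1X_3$, because
$$E(2,1)=X_2Y_1+Y_3Z_2+Z_1X_3 .$$
Now multiply $E(1,3)=X_1Y_3+Y_2Z_1+Z_3X_2$ by $X_3Y_2$. The result is
$$0\equiv X_1Y_2(X_3Y_3)+Y_2^2Z_1X_3+(X_2Y_2)(Z_3X_3)\equiv-P_Zm+A_Y+A_X,$$
where
$$A_X=P_YP_Z\,Y_3Z_2,\qquad A_Y=P_ZP_X\,Z_1X_3,\qquad A_Z=P_XP_Y\,X_2Y_1 .$$
The simultaneous cyclic permutation of $X,Y,Z$ and of $1,2,3$ preserves the ideal and fixes $m$. So we also have $P_Xm\equiv A_Y+A_Z$ and $P_Ym\equiv A_Z+A_X$. Solving these three congruences gives $A_X\equiv X_0m$, $A_Y\equiv Y_0m$, $A_Z\equiv Z_0m$. Therefore
$$2mE(0,0)=(P_XX_0+P_YY_0+P_ZZ_0)\,m\equiv P_XP_YP_Z\,E(2,1)\equiv0 .$$
This proves the claim.

Thus $\sum h_{\chi,\chi'}E(\chi,\chi')=0$ for suitable cubics $h_{\chi,\chi'}$ with $h_{0,0}=m$. Put $f_{(a,b,c)}=\sum\chi(a)\chi'(b)h_{\chi,\chi'}$. Then $\sum f_\Delta Q_\Delta=0$ and $\sum f_\Delta=16m$.
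\end{proof}

Consider chord diagrams of degree $11$ in $T^2\times[0,1]$, or equivalently in $T^2$, with circles $C_1,C_2,C_3$ in the classes $2e_1,2e_2,2e_3$ and null-homotopic circles $O_1,\dots,O_4$. Indices of the $C_i$ are read modulo $3$. Such a diagram is \textit{admissible} if its chords are as follows:

\smallskip
\noindent (i)\quad three chords forming a \textit{chain} from $C_1$ through $O_1$ and $O_2$, in either order, to $C_2$;

\noindent (ii)\quad three chords forming a chain from $C_1$ through $O_3$ and $O_4$, in either order, to $C_3$;

\noindent (iii)\quad five \textit{main chords}, each joining two different circles $C_i$.

\smallskip
\noindent Each chain has the sign $+1$ if it meets its two circles in increasing order and $-1$ otherwise. Let $\operatorname{sgn}(D)$ be the product of the two signs.

Parametrize $C_i$ by $\R/2\Z$ and choose lifts $g_i:\R\to\R^2$, so that $g_i(s+2)=g_i(s)+2e_i$. A main chord or a chain determines a homotopy class of paths from $C_i$ to $C_j$. Choose parameters $s,s'\in\R$ for its ends. The lift of the path which starts at $g_i(s)$ ends at
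$$g_j(s')+ne_i-n'e_j$$
for unique integers $n,n'$. The class of $ne_i-n'e_j$ in $G$ is the \textit{type} of the chord or chain. The pairs $(s,n)$ and $(s',n')$ are the \textit{coordinates} of its ends. They are defined modulo $(2,2)$ and do not depend on the direction of the path. \textit{We always choose the lifts so that both chains have type $0$.}

For a main chord $c$ of type $a$, let $\partial_c$ be the derivative with respect to $x_a$, $y_a$ or $z_a$, according as $c$ joins $C_1$ and $C_2$, $C_1$ and $C_3$, or $C_2$ and $C_3$.

A \textit{corner} at $C_i$ is a pair $(c,c')$ of main chords such that $c$ joins $C_i$ to $C_{i+1}$ and $c'$ joins $C_i$ to $C_{i-1}$. There is a unique triangle $\Delta=\Delta(c,c')$ with $\partial_c\partial_{c'}Q_\Delta\ne0$. Let $f(c,c')\in\Q$ be the result of applying to $f_\Delta$ the derivatives of the other three main chords. If $(s,n)$ and $(s',n')$ now denote the coordinates of the ends of $c$ and $c'$ on $C_i$, put
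$$d(c,c')=\Bigl\lfloor\frac{s-s'}2\Bigr\rfloor-\frac{n-n'}2 .$$
This does not depend on the representatives of the coordinates or on the parametrization of $C_i$, and it is constant along homotopies. Define
$$w(D)=\operatorname{sgn}(D)\sum_{\text{corners }(c,c')}d(c,c')\,f(c,c')$$
if $D$ is admissible, and $w(D)=0$ for all other diagrams.

\begin{lemma}
The function $w$ is a well-defined weight system. Suppose that the arcs $1,2,3$ in {\rm (4T)} lie on $C_1,C_2,C_3$, that the diagrams are admissible, and that $c_1,c_2,c_3$ are the other main chords. Then the value of $w$ on each of the three commutators is
\begin{equation}\label{comm}
\operatorname{sgn}(D)\,\partial_{c_1}\partial_{c_2}\partial_{c_3}f_\Delta,
\end{equation}
where $\Delta$ consists of the types of $t_{12},t_{13},t_{23}$.
\end{lemma}

\begin{proof}
Replace the lifts $g_i$ by $g_i+u_i$. Since the chains keep type $0$, the $u_i$ are congruent modulo $2\Z^2$, and no type changes. Write $u_i-u_j=\mu_{ij}e_i-\mu_{ji}e_j$. For a chord from $C_i$ to $C_j$ the integer coordinate on $C_i$ increases by $\mu_{ij}$. Summing over $(i,j)=(1,2),(2,3),(3,1)$ gives
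$$\sum_i(\mu_{i,i+1}-\mu_{i,i-1})e_i=0 .$$
So the three coefficients are $\nu,-\nu,\nu$ for some integer $\nu$. These are the signs of the three monomials of $Q_\Delta$. Thus $d(c,c')$ changes by $-\frac\nu2\partial_c\partial_{c'}Q_{\Delta(c,c')}$. By the Leibniz rule $w(D)$ changes by
$$-\frac\nu2\operatorname{sgn}(D)\Bigl(\prod_{c\text{ main}}\partial_c\Bigr)\sum_\Delta f_\Delta Q_\Delta=0 .$$
So $w$ is well-defined. It satisfies (1T) because no chord of an admissible diagram has both ends on the same circle.

Exchanging two adjacent chord ends does not affect admissibility, signs or types. It has no effect on $w$ unless the two chords form a corner at this circle. If they do, then $d$ changes by one for this corner and is unchanged for all others. So if the three arcs of (4T) do not lie on the three different circles $C_i$, all three commutators have weight zero. If they do, the types of $t_{12},t_{13},t_{23}$ add up to zero, and each commutator $[t_{i,i-1},t_{i,i+1}]$ has the weight \eqref{comm}.
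\end{proof}

\section{Proof of theorem 2}

The three closed geodesics through $0\in T^2$ with directions $e_1,e_2,e_3$ are disjoint outside a small disk around $0$. Replace each of them by a \textit{band} of two parallel strands. We regard $e_2$ as the upward direction in the disk, so that the bands enter from below in the order $1,2,3$. A tangle $T$ with six upward strands, and possibly closed components, can be inserted over the disk. This gives a link $\cl(T)\subset T^2\times[0,1]$. Products of tangles are read from bottom to top, and $\otimes$ denotes juxtaposition.

\begin{lemma}
Let $A,B,C$ be tangles with four upward strands, in each of which the two left strands change places with the two right strands. Let $1$ be the trivial tangle with two strands. Then the links
$$\cl\bigl((A\otimes1)(1\otimes B)(C\otimes1)\bigr)\quad\text{and}\quad\cl\bigl((1\otimes C)(B\otimes1)(1\otimes A)\bigr)$$
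are isotopic.
\end{lemma}

\begin{proof}
Translate the third geodesic by $\delta e_1$. For $0<\delta<1$ the three geodesics have exactly three double points and no triple point. Insert $A$, $B$, $C$ at the crossings of the bands $1$ and $2$, $1$ and $3$, $2$ and $3$ respectively. This is an isotopy of links with parameter $\delta$. For $\delta$ near $0$ and near $1$ it gives the two links of the lemma.
\end{proof}

Next we work with ordinary chord diagrams on upward strands and the circles $O_1,\dots,O_4$, modulo (1T) and (4T). Let $p_{12}$ be the chain from strand $1$ through $O_1,O_2$ to strand $2$, minus the chain through $O_2,O_1$. Define $p_{13}$ in the same way, using $O_3,O_4$ and the strands $1$ and $3$. For $i+j+k=3$ put
\begin{equation}\label{abc}
\alpha=p_{12}t_{12}^i,\qquad\beta=p_{13}t_{13}^j,\qquad\gamma=t_{23}^k,\qquad r_{ijk}=\frac{2^{i+k}}{i!\,j!\,k!}.
\end{equation}

\begin{lemma}
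$\displaystyle\sum_{i+j+k=3}r_{ijk}\,(\alpha\beta\gamma-\gamma\beta\alpha)=0$.
\end{lemma}

\begin{proof}
We compute with Jacobi diagrams \cite{B1}. Consider a circle with just two vertices, inserted into an edge next to a trivalent vertex. By STU this equals the difference of the two cyclic orders of three edges ending on the circle. So the circle can be moved to either of the other two edges at the vertex.

Now let two such circles lie on one edge at a trivalent vertex. Move the first to the second edge and the second to the third edge, and then bring back the first and the second, in this order. This exchanges the two circles. So $p_{12}$ and $p_{13}$ vanish when one of their ends is attached to a trivalent vertex. By STU their ends commute with all other chord ends.

The sum is therefore $p_{12}p_{13}$ times the part of degree $3$ of
$$e^{xt_{12}}e^{yt_{13}}e^{zt_{23}}-e^{zt_{23}}e^{yt_{13}}e^{xt_{12}},\qquad(x,y,z)=(2,1,2).$$
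If $L_1+L_2+L_3+\cdots$ is the logarithm of the first product, ordered by degree, then that of the second is $L_1-L_2+L_3-\cdots$. By (4T) we have $L_2=\frac12(xy-xz+yz)[t_{12},t_{13}]=0$. So the products agree up to degree $3$.
\end{proof}

\begin{remark}
The condition $xy-xz+yz=0$, or $1/y=1/x+1/z$, is the relation between the parameters in Yang's solution of the Yang-Baxter equation \cite{Y}. The only purpose of $p_{12}$ and $p_{13}$ is to fix the lifts in section 4 without disturbing lemma 9. They were suggested by Patureau-Mirand's use of Vogel's zero divisor \cite{P}, which also gives a non-zero diagram that is killed by attaching an edge.
\end{remark}

We need the Kontsevich integral $\mathcal Z$ of parenthesized tangles in a ball, defined by a rational Drinfeld associator \cite{B2}, \cite{LM}. It has the following properties.

\smallskip
\noindent (Z1)\quad It maps a singular tangle to its chord diagram plus terms of higher degree. So, for a fixed underlying $1$-manifold, it identifies the span of the tangles modulo singular tangles with $12$ double points with the space of chord diagrams of degree $\le11$.

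\noindent (Z2)\quad It is compatible with products and juxtaposition.

\noindent (Z3)\quad The regrouping $(IJ)K\to I(JK)$ of three blocks of upward strands has the value
$$\Phi=1+\epsilon\,[t_{IJ},t_{JK}]+(\text{degree}\ge3),\qquad\epsilon=\pm\tfrac1{24},$$
where $t_{IJ}$ is the sum of all chords between the blocks $I$ and $J$.

\begin{proof}[Proof of theorem 2]
First let $M=T^2\times[0,1]$. Suppose that the weight system $w$ of lemma 7 is the symbol of $v$.

Consider six-strand tangles with closed components $O_1,\dots,O_4$, which reverse the order of the three bands and exchange the two strands within each band. Their closures have components $C_1,C_2,C_3$ in the classes $2e_i$. Parenthesize the three bands from the left at both ends. By (Z1) there is a functional $\mathcal F$ on chord diagrams with $v\circ\cl=\mathcal F\circ\mathcal Z$. It vanishes in degree $\ge12$, and in degree $11$ it is $w\circ\cl$. By (Z1), (Z2) and lemma 8,
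\begin{equation}\label{ybtrace}
\mathcal F\bigl((a\otimes1)\Phi(1\otimes b)\Phi^{-1}(c\otimes1)\bigr)
=\mathcal F\bigl(\Phi(1\otimes c)\Phi^{-1}(b\otimes1)\Phi(1\otimes a)\Phi^{-1}\bigr)
\end{equation}
for \textit{all} chord diagrams $a,b,c$ on the underlying $1$-manifolds of suitable tangles $A,B,C$.

Call the strands of the $i$-th band $i$ and $i'$, and let $s_i$ be the diagram without chords which exchanges them. Put $s=s_1s_2s_3$. The exchanges of whole bands are suppressed in the notation. Let $\alpha,\beta,\gamma$ be homogeneous elements of total degree $9$, without permutations, on the bands $1,2$, on the bands $1,3$ and on the bands $2,3$ respectively. Take $a=s_1s_2\alpha$, $b=s_3\beta$ and $c=\gamma$. Then
$$abc=s\,\alpha\beta\gamma,\qquad cba=s\,\gamma'\beta'\alpha,\qquad\text{where }\ \beta'=s_1\beta s_1,\quad\gamma'=s_2s_3\gamma s_2s_3 .$$

Let $\tau$ be the sum of the eight commutators $[t_{lm},t_{mn}]$ with $l\in\{1,1'\}$, $m\in\{2,2'\}$, $n\in\{3,3'\}$. By (4T) the quadratic term of $\Phi$ is $\epsilon\tau$ or $-\epsilon\tau$, according as the order of the bands at its level is an even or odd permutation. On the left of \eqref{ybtrace} the orders are $213$ and $231$, so each of the two factors $\Phi^{\pm1}$ contributes $-\epsilon\tau$. On the right they are $123$, $132$, $312$, $321$, so each of the four factors contributes $+\epsilon\tau$. These terms have degree $11$, and all further terms have degree $\ge12$. By \eqref{comm} the value of $w$ on a term containing $\tau$ does not depend on the order of the factors after $s$. Writing $w$ for $w\circ\cl$, we obtain
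\begin{equation}\label{step}
\mathcal F(s\alpha\beta\gamma)-2\epsilon\,w(s\alpha\beta\gamma\tau)
=\mathcal F(s\gamma'\beta'\alpha)+4\epsilon\,w(s\gamma'\beta'\alpha\tau).
\end{equation}

Now take $\alpha,\beta,\gamma$ from \eqref{abc}. Then $\alpha$, $\beta'$, $\gamma'$ lie on the disjoint pairs of strands $\{1,2\}$, $\{1',3\}$, $\{2',3'\}$, so they commute. Apply \eqref{step} to $(\alpha,\beta,\gamma)$ and to $(\alpha,\beta',\gamma')$ and add. The result is
\begin{equation}\label{period}
\mathcal F\bigl(s(\alpha\beta\gamma-\gamma\beta\alpha)\bigr)
=6\epsilon\bigl(w(s\alpha\beta\gamma\tau)+w(s\alpha\beta'\gamma'\tau)\bigr).
\end{equation}

To evaluate the right hand side, lift $C_i$ so that the strand $i$ lies in the disk around the origin. Then the strand $i'$ lies in the disk around $e_i$. Label these two strands by $\delta_i=0$ and $\delta_i=1$. A chord between the bands $i$ and $j$ has type $\delta_ie_i+\delta_je_j$. In $s\alpha\beta\gamma$ both chains and all three main chords have type $0$. The first two entries of the eight triangles contributed by $\tau$ are
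$$(\delta_1e_1+\delta_2e_2,\ \ \delta_1e_1+\delta_3e_3).$$
In $s\alpha\beta'\gamma'$ the second chain has type $e_1$, so we must translate the lift of $C_3$ by $e_1$. After this all three main chords again have type $0$, since $e_1+e_2+e_3=0$ in $G$. The eight triangles now begin with
$$(\delta_1e_1+\delta_2e_2,\ \ (\delta_1+1)e_1+\delta_3e_3).$$
Together the two lists contain each of the sixteen triangles once. The signs of the four terms of $p_{12}p_{13}$ agree with $\operatorname{sgn}(D)$. So by \eqref{comm} the right hand side of \eqref{period} is
$$24\epsilon\;\partial_{x_0}^i\partial_{y_0}^j\partial_{z_0}^k\sum_\Delta f_\Delta .$$
By lemma 6 this is non-zero for $(i,j,k)=(1,1,1)$ and zero otherwise. Multiply \eqref{period} by $r_{ijk}$ and sum over $i+j+k=3$. The right hand side is not zero, but the left hand side vanishes by lemma 9. This contradiction proves the theorem for $T^2\times[0,1]$.

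Finally let $T^2\times[0,1]\subset M$ be $\pi_1$-injective. We claim that two admissible diagrams in $T^2$ which become equal in $M$ are already equal in $T^2$. They are given by two homomorphisms $\theta,\theta'$ from the fundamental group of the same connected graph to $\Z^2$, which are conjugate by some $g\in\pi_1(M)$. Both send $C_i$ to $2e_i$, so $g$ centralizes $2\Z^2$. Hence $2\theta'=2\theta$, and $\theta'=\theta$.

So $w$ defines a function on the diagrams in $M$ which come from admissible diagrams in $T^2$. Extend it by zero. The diagrams of a four-term relation in $M$ have a common collapse. So if one of them can be deformed into $T^2$, the relation comes from a four-term relation in $T^2$. Relation (1T) is clear. Thus the extension is a weight system in $M$. An invariant with this symbol would restrict to an invariant of links in $T^2\times[0,1]$, in the homotopy classes considered above, with symbol $w$. This is impossible.
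\end{proof}

\begin{remark}
The isotopy of lemma 8 comes from an isotopy of link diagrams on $T^2$, so it preserves blackboard framings. The proof for $T^2\times[0,1]$ therefore also applies to invariants of framed links. One uses the framed integral of \cite{LM}, restricted to tangles all of whose components have even framing number.
\end{remark}

\end{document}
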